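# The degree of the trace field of a hyperbolic Dehn filling

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M$ be an orientable hyperbolic 3-manifold of finite volume with one cusp. By a theorem of Thurston [Th], all but finitely many of its Dehn fillings $M_{p/q}$ are closed hyperbolic manifolds. Each of them determines a number field, its trace field. Hodgson observed that the degree of this field tends to infinity with $|p|+|q|$ (see Long–Reid [LR]), and Jeon [Je] studied the same question for several cusps. One would like to know the rate of growth. Garoufalidis and Jeon [GJ] deduced the following statement from Lehmer's conjecture.

**Conjecture 1.** *There is a constant $C=C(M)$ such that, whenever $M_{p/q}$ is hyperbolic, the degree of its trace field lies between $C^{-1}\max(|p|,|q|)$ and $C\max(|p|,|q|)$.*

Lehmer's conjecture is needed only for the lower bound. In this article we prove Conjecture 1 unconditionally.

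### 1.1. Trace fields, heights and initial forms

We fix a basis $\mu,\lambda$ of the peripheral subgroup of $\pi_1(M)$. For coprime integers $p,q$, the manifold $M_{p/q}$ is the filling in which $\mu^p\lambda^q$ becomes trivial.

**Definition 1.** Let $\rho$ be a lift to $\mathrm{SL}_2(\mathbb C)$ of the holonomy of a closed orientable hyperbolic 3-manifold $W$. The *trace field* $K(W)$ is generated by the numbers $\operatorname{tr}\rho(\gamma)$, for $\gamma\in\pi_1(W)$. The *invariant trace field* $k(W)\subset K(W)$ is generated by the numbers $\operatorname{tr}\rho(\gamma^2)$. Both are number fields [MR].

**Definition 2.** Let $\alpha\neq0$ be an algebraic number with conjugates $\alpha_1,\dots,\alpha_d$, and let $a_0>0$ be the leading coefficient of its minimal polynomial over $\mathbb Z$. We put
$$m(\alpha)=\log a_0+\sum_{i=1}^d\log^+|\alpha_i|,\qquad Q(\alpha)=\sum_{i=1}^d\bigl(\log^+|\alpha_i|\bigr)^2 .$$
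Lehmer's conjecture asserts that $m(\alpha)$ is bounded below by a positive absolute constant when $\alpha$ is not a root of unity.

**Definition 3.** Let $F=\sum_{s\in S}c_sz^s$ be a non-zero Laurent polynomial in $z=(z_1,\dots,z_r)$, with non-zero integer coefficients $c_s$. For $w\in\mathbb R^r\setminus\{0\}$, let $S_w$ be the subset of $S$ on which $\langle w,\cdot\rangle$ is maximal. The *initial form* of $F$ in the direction $w$ is $F_w=\sum_{s\in S_w}c_sz^s$. We call it *cyclotomic* if
$$F_w=c\,z^{s_0}\prod_{i=1}^{l}(z^{e_i}-\omega_i),\tag{1}$$
where $l\ge0$, $c$ is a constant, the $e_i$ lie in $\mathbb Z^r\setminus\{0\}$, and the $\omega_i$ are roots of unity.

We write $\|\cdot\|$ for the Euclidean norm. For $a\in\mathbb Z^r$ we write $t^a=(t^{a_1},\dots,t^{a_r})$.

### 1.2. Results

Put $N=\max(|p|,|q|)$. If Dobrowolski's theorem [Do] is used in place of Lehmer's conjecture, one obtains a lower bound of order $N(\log\log N/\log N)^3$ for the degree. One can also use Dimitrov's proof [Di] of the Schinzel–Zassenhaus conjecture; as I recall, this possibility is already considered in [GJ]. It gives a bound of order $N/\log N$. It gives a linear bound as long as $p/q$ stays away from the boundary slopes detected by the $A$-polynomial. We obtain a linear bound for all slopes at once.

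**Theorem 1.** *Let $M$ be an orientable hyperbolic 3-manifold of finite volume with one cusp. There is a constant $C$, depending only on $M$ and on the basis $\mu,\lambda$, such that every hyperbolic filling satisfies*
$$C^{-1}\max(|p|,|q|)\le[k(M_{p/q}):\mathbb Q]\le[K(M_{p/q}):\mathbb Q]\le C\max(|p|,|q|).$$

By Neumann–Zagier [NZ], the length $\ell$ of the core geodesic of $M_{p/q}$ has order $N^{-2}$. The degree of the trace field therefore has order $\ell^{-1/2}$.

Theorem 1 follows from a statement about lacunary polynomials, which includes Lehmer's inequality for all their irreducible factors.

**Theorem 2.** *Let $F$ be as in Definition 3, and let $\Omega$ be a compact set of unit vectors such that $F_w$ is cyclotomic for every $w\in\Omega$. There are a finite set $\mathcal E\subset\mathbb Z^r\setminus\{0\}$ and a constant $c>0$ with the following property.*

*Let $a\in\mathbb Z^r\setminus\{0\}$ satisfy $a/\|a\|\in\Omega$ and $\langle e,a\rangle\ne0$ for all $e\in\mathcal E$. Then $F(t^a)$ is not identically zero, and each of its non-zero roots $\alpha$ that is not a root of unity satisfies*
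$$[\mathbb Q(\alpha):\mathbb Q]\ge c\,\|a\|\qquad\text{and}\qquad m(\alpha)\ge c .$$
*In particular, the number of non-cyclotomic irreducible factors of $F(t^a)$ in $\mathbb Q[t,t^{-1}]$ is bounded independently of $a$.*

Suppose that $r=2$ and that the zeros of all edge polynomials of $F$ are roots of unity. Then $\Omega$ may be the whole circle, and only finitely many primitive vectors $a$ are excluded. This applies to $A$-polynomials, and also to the polynomials $x+x^{-1}+y+y^{-1}+k$ with $k\in\mathbb Z$.

The polynomial $F=y(x-1)-1$ shows why a bound on the largest conjugate is not enough. The polynomial $F(t,t^n)$ has a real root with $\log t\sim(\log n)/n$, so such a bound loses a logarithm. However, very few roots lie this far from the unit circle. To exploit this, we prove a version of Dimitrov's theorem in quadratic mean.

**Theorem 3.** *If $\alpha$ is a non-zero algebraic integer of degree $d$ that is not a root of unity, then $Q(\alpha)\ge 1/(160\,d)$.*

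This is an inequality of the kind predicted by the $L^2$ form of Lehmer's problem, formulated by Fili and Miner [FM].

The proof has three steps. The arithmetic input is a congruence coming from the fact that squaring lifts the Frobenius map at $2$. Congruences of this type were brought into Lehmer's problem by Dobrowolski [Do]. Their use to produce a square root with integer coefficients, to which Pólya's rationality theorem is applied, is due to Dimitrov [Di].

Dimitrov then bounds the capacity of a union of radial segments by a theorem of Dubinin [Du], which involves only the longest segment. In the second step we bound this capacity with an explicit auxiliary function instead. Each segment then costs the square of the logarithmic length by which it leaves the unit disc. This gives Theorem 3.

In the last step we show that the proportion of roots of $F(t^a)$ with $\log|t|\ge K/\|a\|$ decreases exponentially in $K$. Hence $Q(\alpha)=O(1/\|a\|)$, and comparison with Theorem 3 bounds the degree from below.

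## 2. Frobenius and capacity

### 2.1. The Frobenius congruence

Let $\alpha$ be a non-zero algebraic integer with conjugates $\alpha_1,\dots,\alpha_d$. For $j\ge1$ put
$$P_j(X)=\prod_{i=1}^d(1-\alpha_i^jX)\in\mathbb Z[X].$$
The following lemma comes from [Di]. We recall its proof.

**Lemma 1.** *The power series $\sqrt{P_4/P_2}$ with constant term $1$ has integer coefficients.*

**Proof.** For $P\in\mathbb Z[X]$, define $\mathcal GP$ by $(\mathcal GP)(X^2)=P(X)P(-X)$. Then $\mathcal GP_j=P_{2j}$. If $P=A(X^2)+XB(X^2)$, then $\mathcal GP=A^2-XB^2$.

This formula has two consequences. First, $\mathcal GP\equiv P\pmod 2$, because $A(X)^2\equiv A(X^2)\pmod 2$ and likewise for $B$. Second, $P\equiv\widetilde P\pmod 2$ implies $\mathcal GP\equiv\mathcal G\widetilde P\pmod 4$.

Therefore $P_2\equiv P_1\pmod 2$ and $P_4\equiv P_2\pmod 4$. Since $P_2(0)=P_4(0)=1$, we can write $P_4/P_2=1+4Y$ with $Y\in X\mathbb Z[[X]]$. The binomial series $\sqrt{1+4Y}$ belongs to $\mathbb Z[[Y]]$. $\square$

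### 2.2. Capacity

We write $\operatorname{cap}H$ for the logarithmic capacity of a compact set $H\subset\mathbb C$.

**Proposition 1** (Pólya). *Let $H\subset\mathbb C$ be compact with connected complement. Let $g$ be holomorphic on $\mathbb P^1(\mathbb C)\setminus H$, with expansion at infinity in $\mathbb Z[[1/z]]$. If $\operatorname{cap}H<1$, then $g$ is rational.*

**Proof.** See [Po]. $\square$

For a real function $\varphi$ on $\mathbb C$, put
$$D(\varphi)=\frac1{2\pi}\int_{\mathbb C}|\nabla\varphi|^2 .$$
This integral is conformally invariant. We denote the associated bilinear form by $D(\cdot,\cdot)$, and the Haar probability measure of the unit circle by $\tau$.

The next lemma is a form of Dirichlet's principle. The same duality between energy and Dirichlet integral is used for heights by Favre and Rivera-Letelier [FRL].

**Lemma 2.** *Let $H\subset\mathbb C$ be a compact connected set with more than one point. Let $\varphi$ be a real Lipschitz function with compact support, such that $\varphi(z)\ge\log^+|z|$ on $H$. Then*
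$$\log\operatorname{cap}H\le 2\int\varphi\,d\tau+D(\varphi).$$

**Proof.** Let $\nu$ be the equilibrium measure of $H$, and put $U(z)=\int\log|z-\zeta|\,d(\nu-\tau)(\zeta)$. The measure $\nu-\tau$ has compact support, total mass zero and finite energy. For such a measure one has the classical identity $D(U)=-\int U\,d(\nu-\tau)$ (see [La, Chapter I]). The potential of $\tau$ is $\log^+|z|$, so
$$D(U)=-\log\operatorname{cap}H+2\int\log^+|z|\,d\nu .$$
Since $\Delta U=2\pi(\nu-\tau)$, we also have $D(U,\varphi)=-\int\varphi\,d(\nu-\tau)$. Expanding $D(U+\varphi)\ge0$ gives
$$\log\operatorname{cap}H\le2\int(\log^+|z|-\varphi)\,d\nu+2\int\varphi\,d\tau+D(\varphi).$$
The first integral is at most $0$, because $\nu$ is supported on $H$. $\square$

## 3. The auxiliary function

**Goal:** to construct a function $\varphi$ that dominates $\log^+|z|$ on a union of radial segments, has negative mean on the unit circle, and has small Dirichlet integral.

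**Proposition 2.** *Let $b_1,\dots,b_n\in\mathbb C^*$ and $H=\bigcup_{i}[0,b_i]$. If $\operatorname{cap}H\ge1$, then*
$$\sum_{i=1}^n(\log^+|b_i|)^2\ge\frac1{4n}.$$

**Proof.** We identify $\mathbb C^*$ with the flat cylinder $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ through $z\mapsto(\log|z|,\arg z)$, and write $\operatorname{dist}$ for the distance on the cylinder. Put
$$\ell_i=\log^+|b_i|,\qquad\theta_i=\arg b_i,\qquad L=\sum_i\ell_i^2 .$$
The distinct directions among the $\theta_i$ cut the unit circle into at most $n$ arcs. Let $\delta_j$ be their lengths and $y_j$ their midpoints. Since $\sum\delta_j=2\pi$, the Cauchy–Schwarz inequality gives
$$G:=\sum_j\delta_j^2\ge\frac{4\pi^2}{n}.\tag{2}$$

Let $x_i$ be the point $(\ell_i,\theta_i)$ of the cylinder, and define
$$\varphi_1=\max_i\bigl(\ell_i-\operatorname{dist}(\cdot,x_i)\bigr)^+,\qquad\varphi_2=\sum_j\Bigl(\frac{\delta_j}2-\operatorname{dist}(\cdot,y_j)\Bigr)^+,\qquad\varphi=\varphi_1-\frac{\varphi_2}{2\pi}.$$
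These functions are Lipschitz and have compact support in $\mathbb C^*$. We extend them by $0$ at the origin.

The function $\varphi_1$ is non-negative, and $\varphi_1(x,\theta_i)\ge x$ for $0\le x\le\ell_i$. It vanishes on the unit circle, which is at distance $\ell_i$ from $x_i$. Its gradient has norm at most $1$ and vanishes outside a union of discs of total area at most $\pi L$. Hence $D(\varphi_1)\le L/2$.

The function $\varphi_2$ vanishes on every ray $\arg z=\theta_i$. Its terms are supported on discs with disjoint interiors, so
$$\int\varphi_2\,d\tau=\frac{G}{8\pi},\qquad D(\varphi_2)=\frac G8 .$$

It follows that $\varphi\ge\log^+|z|$ on $H$. Put $\sigma=\sqrt{G/(8\pi^2)}$. Then
$$2\int\varphi\,d\tau=-\sigma^2,\qquad\sqrt{D(\varphi)}\le\sqrt{L/2}+\frac\sigma2 .$$
Lemma 2 and the hypothesis $\operatorname{cap}H\ge1$ give $\sigma\le\sqrt{L/2}+\sigma/2$. Thus $L\ge\sigma^2/2=G/(16\pi^2)$, and (2) completes the proof. $\square$

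**Proof of Theorem 3.** We argue by induction on $d$.

Suppose first that $\alpha^2$ has degree less than $d$. Its degree is then $d/2$, and the conjugates of $\alpha$ are the two square roots of each conjugate of $\alpha^2$. Hence $Q(\alpha)=Q(\alpha^2)/2$, and the result follows from the induction hypothesis.

Suppose now that $\alpha^2$ has degree $d$, so that $P_2$ has $d$ simple roots. Put
$$H=\bigcup_{i=1}^d\bigl([0,\alpha_i^2]\cup[0,\alpha_i^4]\bigr),\qquad g(z)=\prod_{i=1}^d\Bigl(1-\frac{\alpha_i^4}{z}\Bigr)^{1/2}\Bigl(1-\frac{\alpha_i^2}{z}\Bigr)^{-1/2},$$
with principal branches. The function $g$ is holomorphic outside $H$, and the complement of $H$ is connected. By Lemma 1, the expansion of $g$ at infinity has integer coefficients.

We check that $g$ is not rational. If it were, $P_2P_4$ would be a square in $\mathbb C[X]$. Every root of $P_2$ would then be a root of $P_4$, and so $P_2=P_4$. This would give $\max|\alpha_i|^2=\max|\alpha_i|^4$, hence $\max|\alpha_i|=1$. By Kronecker's theorem, $\alpha$ would be a root of unity.

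Proposition 1 therefore gives $\operatorname{cap}H\ge1$. Proposition 2, applied with $n=2d$, yields
$$4Q(\alpha)+16Q(\alpha)\ge\frac1{8d}.\qquad\square$$

## 4. Roots far from the unit circle

### 4.1. Setting

Let $F$ and $\Omega$ be as in Theorem 2, and let $k$ be the number of terms of $F$. Only finitely many polynomials occur as $F_w$ with $w\in\Omega$. We fix a factorization (1) for each of them, and let $\mathcal B$ be the finite set of pairs $(e,\omega)$ that appear.

Let $\mathcal E$ consist of the vectors $e$ occurring in $\mathcal B$, together with the differences of distinct elements of $S$.

We fix a vector $a$ as in Theorem 2, and from now on we put
$$N=\|a\|,\qquad f(t)=F(t^a).$$
By the choice of $\mathcal E$, the Laurent polynomial $f$ has exactly $k$ terms, with the same coefficients as $F$. The difference between its largest and smallest exponents is at most $C_1N$. Here and below, $C_1,C_2,\dots$ are positive constants depending only on $F$ and $\Omega$. Roots are always non-zero and are counted with multiplicity.

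### 4.2. Two lemmas

The first lemma says that a point of $F=0$ which is far out in a direction of $\Omega$ lies exponentially close to one of finitely many torsion cosets.

**Lemma 3.** *Let $v$ be a place of $\mathbb Q$. There are $R_v\ge1$ and $\kappa_v>0$ with the following property. Let $|\cdot|$ be any extension of $|\cdot|_v$ to $\overline{\mathbb Q}$. Let $z\in(\overline{\mathbb Q}^*)^r$ be a zero of $F$, and put $u=(\log|z_1|,\dots,\log|z_r|)$. If $\|u\|\ge R_v$ and $u/\|u\|\in\Omega$, then some $(e,\omega)\in\mathcal B$ satisfies*
$$|z^e-\omega|\le\exp(-\kappa_v\|u\|)\le\tfrac12 .$$

**Proof.** For each $w\in\Omega$ there are a neighbourhood $V_w$ of $w$ in the unit sphere and a number $\eta_w>0$ such that
$$\langle w',s\rangle\le\max_{s'\in S_w}\langle w',s'\rangle-\eta_w\qquad\text{for all }w'\in V_w\text{ and }s\in S\setminus S_w .$$
Finitely many of the $V_w$ cover $\Omega$. Let $\eta$ be the least of the corresponding $\eta_w$, and choose one of these $w$ with $u/\|u\|\in V_w$. Since $F(z)=0$, we have
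$$|F_w(z)|=\Bigl|\sum_{s\notin S_w}c_sz^s\Bigr|\ll\exp(-\eta\|u\|)\max_{s\in S_w}|z^s| .$$
The implied constants in this proof depend only on $F$, $\Omega$ and $v$.

The Newton polytope of a product is the sum of the Newton polytopes of its factors. So (1) gives
$$\max_{s\in S_w}|z^s|=|z^{s_0}|\prod_{i=1}^l\max(1,|z^{e_i}|).$$
Moreover, the constant $c$ in (1) is a coefficient of $F$ multiplied by a root of unity. Therefore
$$\prod_{i=1}^l\frac{|z^{e_i}-\omega_i|}{\max(1,|z^{e_i}|)}\ll\exp(-\eta\|u\|).$$

If $\|u\|$ is large, this forces $l\ge1$, and one of the factors is at most $\varepsilon=\exp(-\eta\|u\|/2l)\le\frac12$. For this factor we have $|z^{e_i}|\le2$, and hence $|z^{e_i}-\omega_i|\le2\varepsilon$. Since $l$ is bounded, the lemma follows on taking $\kappa_v$ small and $R_v$ large. $\square$

The second lemma is the classical bound for the number of zeros of a lacunary polynomial in a sector (compare Hayman [Ha]).

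**Lemma 4.** *A closed sector with vertex $0$ and angle $\delta\le\pi$ contains at most $C_1N\delta/2\pi+k$ roots of $f$.*

**Proof.** By enlarging the sector slightly and then passing to the limit, we may assume that its two sides contain no root. We apply the argument principle to the part of the sector where $\rho\le|t|\le1/\rho$, and let $\rho$ tend to $0$. The two circular arcs contribute at most $C_1N\delta+o(1)$ to the change in $\arg f$.

Consider a side $t=xe^{i\theta}$, with $x>0$. Choose $\psi$ so that $\operatorname{Re}\bigl(e^{i\psi}f(xe^{i\theta})\bigr)$ is not identically zero. This is a real Laurent polynomial in $x$ with at most $k$ terms. By Descartes' rule it has at most $k-1$ positive zeros, which divide the side into at most $k$ intervals. On each interval $f$ stays in a half-plane, so $\arg f$ changes by at most $\pi$. The two sides together therefore contribute at most $2k\pi$. $\square$

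### 4.3. Counting the roots

For a root $t$ of $f$ with $|t|>1$, put $K(t)=N\log|t|$.

**Proposition 3.** *Let $\kappa=\kappa_\infty$. For every $K\ge0$, the number of roots of $f$ with $|t|>1$ and $K(t)\ge K$ is at most $C_2N\exp(-\kappa K)$.*

**Proof.** Since $f$ has at most $C_1N$ roots, we may assume that $K\ge R_\infty$ and that $\varepsilon:=\exp(-\kappa K)\le\frac12$.

Let $t$ be one of the roots to be counted, and apply Lemma 3 to $z=t^a$. Here $u=(\log|t|)\,a$, so $\|u\|=K(t)$ and $u/\|u\|\in\Omega$. We obtain a pair $(e,\omega)\in\mathcal B$ such that
$$|t^n-\omega|\le\varepsilon,\qquad\text{where }n=\langle e,a\rangle\ne0.\tag{3}$$
Fix a pair $(e,\omega)$ for which at least one of these roots satisfies (3).

Taking moduli in (3) gives $|n|\log|t|\le2\varepsilon$. Since $\log|t|\ge K/N\ge1/N$, we get
$$|n|\le2\varepsilon N.\tag{4}$$

Taking arguments in (3) shows that $\arg t^n$ is within $\pi\varepsilon/2$ of $\arg\omega$. The solutions of (3) therefore lie in $|n|$ sectors, each of angle $\pi\varepsilon/|n|$. By Lemma 4 and (4), the number of roots of $f$ in these sectors is at most
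$$|n|\Bigl(\frac{C_1N\varepsilon}{2|n|}+k\Bigr)\le\Bigl(\frac{C_1}2+2k\Bigr)N\varepsilon .$$
Summing over $\mathcal B$ proves the proposition. $\square$

**Corollary 1.** *For every integer $J\ge0$,*
$$\sum_{\substack{f(t)=0,\ |t|>1\\K(t)\ge J}}K(t)^2\le\beta(J)\,N,\qquad\text{where}\quad\beta(J)=C_2\sum_{j\ge J}(j+1)^2\exp(-\kappa j).$$

**Proof.** Group the roots according to the integer part of $K(t)$, and apply Proposition 3. $\square$

The numbers $\beta(J)$ do not depend on $a$, and they tend to $0$ as $J\to\infty$.

## 5. Conclusion

**Proof of Theorem 2.** We saw in §4.1 that $f\ne0$. Let $\alpha$ be a root of $f$ that is not a root of unity, and let $d\le C_1N$ be its degree.

*Suppose that $\alpha$ is not an algebraic integer.* Then $m(\alpha)\ge\log2$. There are a prime $v$ and an extension $|\cdot|$ of $|\cdot|_v$ with $|\alpha|>1$. The prime $v$ divides the leading coefficient of $f$, which is a coefficient of $F$. So $v$ lies in a finite set that does not depend on $a$.

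We claim that $N\log|\alpha|<R_v$. Otherwise Lemma 3 would give $|\alpha^{\langle e,a\rangle}-\omega|<1$ for some $(e,\omega)\in\mathcal B$. This would imply $|\alpha|^{\langle e,a\rangle}=1$, which is impossible because $\langle e,a\rangle\neq0$.

On the other hand, ramification indices in $\mathbb Q(\alpha)$ are at most $d$, so $\log|\alpha|\ge(\log2)/d$. Hence $d\ge N(\log2)/R_v$.

*Suppose that $\alpha$ is an algebraic integer.* Its conjugates are roots of $f$. Theorem 3 and Corollary 1 give
$$\frac{N^2}{160\,d}\le N^2Q(\alpha)=\sum_{|\alpha_i|>1}K(\alpha_i)^2\le\beta(0)N,\tag{5}$$
and therefore $d\ge N/(160\beta(0))$.

To bound $m(\alpha)$, fix $J\ge1$ with $\beta(J)\le1/(320C_1)$. The left side of (5) is at least $N/(160C_1)$. By Corollary 1, the conjugates with $0<K(\alpha_i)<J$ then contribute at least $N/(320C_1)$ to the sum in (5). Hence
$$m(\alpha)=\frac1N\sum_{|\alpha_i|>1}K(\alpha_i)\ge\frac1{NJ}\sum_{0<K(\alpha_i)<J}K(\alpha_i)^2\ge\frac1{320\,C_1J}.$$

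In both cases $d\ge cN$ and $m(\alpha)\ge c$, for a constant $c>0$ independent of $a$. It follows that $f$ has at most $C_1/c$ non-cyclotomic irreducible factors. $\square$

To pass to Dehn fillings, we use the basic properties of the $A$-polynomial.

**Proposition 4** (Cooper–Culler–Gillet–Long–Shalen). *There are a non-zero polynomial $A_M\in\mathbb Z[x,y]$ and a finite set $T\subset(\mathbb C^*)^2$ with the following properties.*

1. *If $\rho:\pi_1(M)\to\mathrm{SL}_2(\mathbb C)$ is a representation, and $x,y$ are the eigenvalues of $\rho(\mu),\rho(\lambda)$ on a common eigenvector, then $A_M(x,y)=0$ or $(x,y)\in T$.*
2. *The zeros of the edge polynomials of $A_M$ are roots of unity.*

**Proof.** See [CCGLS]. $\square$

By the second property, every initial form of $A_M$ is cyclotomic. Theorem 2 therefore applies to $A_M$, with $\Omega$ equal to the whole unit circle.

**Proof of Theorem 1.** By enlarging $C$, we may discard finitely many slopes. So we assume that $M_{p/q}$ is hyperbolic and that the core $\gamma$ of the added solid torus is a geodesic [Th]. Let $\rho$ be a lift of the holonomy of $M_{p/q}$ to $\mathrm{SL}_2(\mathbb C)$, and let $t$ be an eigenvalue of $\rho(\gamma)$. Since $\rho(\gamma)$ is loxodromic, $|t|\ne1$.

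Choose integers $p',q'$ with $pq'-qp'=1$. We may take $\gamma=\mu^{p'}\lambda^{q'}$, and then $\mu=\gamma^{-q}$ and $\lambda=\gamma^p$ in $\pi_1(M_{p/q})$. The corresponding pair of eigenvalues is
$$(x,y)=t^a,\qquad a=(-q,p).$$
The non-zero vector $(\log|x|,\log|y|)$ determines the slope $p/q$. After discarding finitely many more slopes, we may therefore assume that $(x,y)\notin T$ and that $a$ is orthogonal to no element of $\mathcal E$.

Then $t$ is a root of the non-zero Laurent polynomial $A_M(t^a)$, and it is not a root of unity. By Theorem 2,
$$c\,\|a\|\le[\mathbb Q(t):\mathbb Q]\le C_1\|a\|.\tag{6}$$

The number $t^2+t^{-2}=\operatorname{tr}\rho(\gamma^2)$ lies in $k(M_{p/q})$. Hence
$$[k(M_{p/q}):\mathbb Q]\ge\tfrac14[\mathbb Q(t):\mathbb Q]\ge\tfrac c4\max(|p|,|q|),$$
which is the lower bound.

The upper bound is known [GJ], but we include the argument. The character variety of $M$ is an affine variety defined over $\mathbb Q$. Its coordinates are finitely many traces, and every other trace is a polynomial in them with rational coefficients [CS]. Consider the closed subset defined by
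$$\operatorname{tr}\mu=x+x^{-1},\qquad\operatorname{tr}\lambda=y+y^{-1},\qquad\operatorname{tr}(\mu\lambda)=xy+(xy)^{-1}.$$
It is defined over $\mathbb Q(t)$. By Bézout's theorem, its number of isolated points is at most a constant $B$ independent of $p/q$.

If a representation has its character in this subset, then it sends $\gamma$ to a matrix of trace $t+t^{-1}\ne\pm2$. Its restriction to the peripheral subgroup is therefore diagonalizable, with eigenvalues $(x,y)^{\pm1}$. So it is trivial on $\mu^p\lambda^q$ and factors through $\pi_1(M_{p/q})$.

By Weil's local rigidity theorem [We], the character of $\rho$ is thus an isolated point of the subset. It has at most $B$ conjugates over $\mathbb Q(t)$, and (6) gives $[K(M_{p/q}):\mathbb Q]\le BC_1\|a\|$. $\square$

**Remark 1.** The argument bounds the number of non-cyclotomic factors of $A_M(t^{-q},t^p)$, but it does not determine that number. Theorem 1 therefore gives the order of magnitude of the degree, and not an asymptotic formula. The argument also does not cover the simultaneous filling of several cusps.
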